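\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\Fqt}{\mathbf{F}_q^{\times}}
\newcommand{\bFq}{\overline{\mathbf{F}}_q}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Ee}{\mathbf{E}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
\newcommand{\ch}{\boldsymbol{\chi}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\KL}{\mathcal{K}\ell}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Swan}{Swan}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
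\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rectangles and small prime factors]{Rectangles and small prime factors: bilinear forms with generalized Kloosterman sums down to $MN=q^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove cancellation in bilinear forms of lengths $M$ and $N$, with arbitrary coefficients and with kernel a generalized Kloosterman sum modulo a prime $q$, as soon as $M,N\geq q^{\delta}$ and $MN\geq q^{1/2+\delta}$. The theorem of Kowalski, Michel and Sawin requires $MN\geq q^{3/4+\delta}$. The result holds for every tuple of characters, and indeed for every irreducible trace function not of the shape $\chi(x)\exp(2\pi i bx/q)$. For this class the exponent $1/2$ is optimal. The saving is a factor $(\log q)^{1/2}$ in general, and it is a power of $q$ once an arbitrarily small proportion of the indices is removed.
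\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Presentation of the results}

Let $q$ be a prime and let $K\colon\Fq\to\Cc$ be a bounded function. Many questions about primes, arithmetic progressions and moments of $L$-functions lead to bilinear forms
$$
B(K,\al,\be)=\sum_{m\leq M}\sum_{n\leq N}\alpha_m\beta_nK(mn)
$$
in which only the size of the coefficients is known. Cauchy's inequality bounds such a form by
$$
\|K\|_{\infty}\|\al\|_2\|\be\|_2(MN)^{1/2}.
$$
We ask how small $M$ and $N$ can be if this bound is to be improved by a factor tending to infinity with $q$.

The central examples are the generalized Kloosterman sums. Put $\psi(x)=\exp(2\pi ix/q)$. For $k\geq 2$ and a tuple $\ch=(\chi_1,\ldots,\chi_k)$ of Dirichlet characters modulo $q$, these sums are
$$
\Kl_k(x;\ch,q)=q^{-\frac{k-1}{2}}\sum_{\substack{y_1,\ldots,y_k\in\Fqt\\ y_1\cdots y_k=x}}\chi_1(y_1)\cdots\chi_k(y_k)\psi(y_1+\cdots+y_k).
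$$
They are bounded by $k$. We write $\Kl_k(x;q)$ when all the characters are trivial.

The P\'olya--Vinogradov method gives cancellation when one length exceeds $q^{1/2+\delta}$ and the other exceeds $q^{\delta}$, see \cite[Th.~1.17]{FKM}. For shorter sums the main tool has been the shift by $+ab$, as used by Friedlander and Iwaniec \cite{FI} and by Fouvry and Michel \cite{FM}. With it, Kowalski, Michel and Sawin obtained a power saving for $\Kl_k(x;q)$ when $MN\geq q^{7/8+\delta}$ in \cite{KMS1}. In \cite{KMS2} they reached the range
\begin{equation}\label{old-range}
M,N\geq q^{\delta},\qquad MN\geq q^{3/4+\delta}
\end{equation}
for all tuples $\ch$ satisfying a condition called NIO, and they describe the exponent $3/4$ as a barrier analogous to that of Burgess. Fouvry, Kowalski, Michel and Sawin \cite{FKMS} have since extended this result, in the same range, to all irreducible sheaves with non-solvable monodromy. For $k=2$, the papers \cite{Pa,MQW,BP} treat composite moduli, and \cite{BP} improves the saving at $M=N=q^{1/2}$. None of these works gives cancellation for Kloosterman sums with arbitrary coefficients when $M,N\leq q^{1/2}$ and $MN\leq q^{3/4}$.

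Our main result, a special case of Theorem~\ref{th-precise}, lowers the exponent $3/4$ to $1/2$.

\begin{theorem}\label{th-main}
Let $k\geq 2$ and $\delta>0$. Let $q$ be a prime, let $\ch$ be any $k$-tuple of characters modulo $q$, let $a\in\Fqt$, and put $K(x)=\Kl_k(ax;\ch,q)$. If the integers $M$ and $N$ satisfy
\begin{equation}\label{new-range}
q^{\delta}\leq M,N<q,\qquad MN\geq q^{1/2+\delta},
\end{equation}
then for arbitrary complex coefficients we have
\begin{align}
B(K,\al,\be)&\ll\|\al\|_2\|\be\|_2\Bigl(\frac{MN}{\log q}\Bigr)^{1/2},\label{main-2}\\
B(K,\al,\be)&\ll\|\al\|_{\infty}\|\be\|_{\infty}\frac{MN}{\log q}.\label{main-inf}
\end{align}
The implied constants depend only on $k$ and $\delta$.
\end{theorem}

For $M=N$, the threshold thus drops from $q^{3/8}$ to $q^{1/4}$, and there is no condition on $\ch$. In fact no hypothesis on monodromy is needed at all. Call an irreducible trace function \emph{exceptional} if it is of the type $\chi(x)\psi(bx)$ (see Definition~\ref{def-trace}).

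\begin{theorem}\label{th-general}
In the range \eqref{new-range}, the bounds \eqref{main-2} and \eqref{main-inf} hold for every irreducible trace function $K$ modulo $q$ which is not exceptional. The implied constants depend only on $\delta$ and on the conductor.
\end{theorem}

\begin{remark}
Both the exponent and the hypothesis in Theorem~\ref{th-general} are best possible.

(1) The function $K(x)=\psi(x^2)$ is not exceptional. If $MN\leq q^{1/2}/3$, then $\operatorname{Re}K(mn)\geq 3/4$ for all $m\leq M$ and $n\leq N$, so there is no cancellation.

(2) If $K$ is exceptional, then some dilate $K(ax)$ is proportional to $\chi(x)$ or to $\chi(x)\psi(x)$. With $\alpha_m=\ov{\chi(m)}$ and $\beta_n=\ov{\chi(n)}$, there is no cancellation for $MN\leq q/10$.
\end{remark}

The saving is only logarithmic because of the integers that have no divisor of moderate size. Away from them we save a power of $q$. The following is a special case of Theorem~\ref{th-two-sided}.

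\begin{theorem}\label{th-power}
Let $K$ be as in Theorem~\ref{th-main} or Theorem~\ref{th-general}, assume \eqref{new-range}, and let $0<\gamma\leq\delta/4$. If every integer in the supports of $\al$ and $\be$ has a divisor in $[q^{\gamma},q^{\delta/4}]$, then
$$
B(K,\al,\be)\ll\|\al\|_2\|\be\|_2(MN)^{1/2}q^{-\gamma/5}.
$$
The implied constant depends only on $\gamma$, $\delta$, and $k$ or the conductor.
\end{theorem}

The values of the coefficients remain arbitrary here. For large $q$, the condition on the supports excludes a proportion $O(\gamma/\delta)$ of the indices, and the excluded set does not depend on $K$.

For $M=N\geq q^{1/3+\delta}$ we can do better, as a consequence of Theorem~\ref{th-one-sided}.

\begin{theorem}\label{th-third}
Let $k\geq 2$, $a\in\Fqt$ and $K(x)=\Kl_k(ax;q)$. Let $\delta>0$, and assume that $MN<q$ and $M^2N\geq q^{1+\delta}$.

\emph{(1)} Let $0<\gamma\leq\delta/2$. If every integer in the support of $\be$ has a divisor in $[q^{\gamma},q^{\delta/2}]$, then for arbitrary $\al$ we have
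$$
B(K,\al,\be)\ll_{k,\gamma,\delta}\|\al\|_2\|\be\|_2(MN)^{1/2}q^{-\gamma\delta/48}.
$$

\emph{(2)} If also $MN^2\geq q^{1+\delta}$, then for arbitrary $\al$ and $\be$ we have
$$
B(K,\al,\be)\ll_{k,\delta}\|\al\|_2\|\be\|_2(MN)^{1/2}\frac{\log\log q}{\log q}.
$$
\end{theorem}

\begin{remark}
One would like a power saving for unrestricted coefficients in the whole range \eqref{new-range}. We do not prove this, and in the range \eqref{old-range} the bounds of \cite{KMS2,FKMS} remain stronger than \eqref{main-2} where they apply. We show in Section~\ref{sec-limit} that \eqref{main-2} and \eqref{main-inf} are sharp for the class of functions having the one property of $K$ that their proof uses.
\end{remark}

\subsection{Application to Kloosterman angles}

Write $\Kl_2(x;q)=2\cos\theta_q(x)$ with $0\leq\theta_q(x)\leq\pi$. Katz \cite{GKM} proved that these angles follow the Sato--Tate law as $x$ runs over $\Fqt$. We obtain the same law on very short product sets with no structure. Related results for arbitrary subsets of $\Fq$ are due to Xi \cite{Xi}.

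\begin{corollary}\label{cor-st}
Fix $\delta>0$. For each prime $q$ in a sequence tending to infinity, choose $a\in\Fqt$, integers $M,N$ satisfying \eqref{new-range}, and sets of integers $\mc{A}\subset[1,M]$ and $\mc{B}\subset[1,N]$. Assume that
$$
\frac{|\mc{A}||\mc{B}|}{MN}\log q\longrightarrow\infty.
$$
Then the angles $\theta_q(amn)$, for $(m,n)\in\mc{A}\times\mc{B}$, become equidistributed for the measure $\frac{2}{\pi}\sin^2\theta\,d\theta$.
\end{corollary}

\subsection{Principle of the method}

We have to bound the operator norm of the matrix $(K(mn))$. If the matrix is cut into rectangular blocks, the square of its norm is at most the sum of the squares of the norms of the blocks. We form the blocks multiplicatively. Write $m=du$ and $n=ev$, where $d$ and $e$ are small primes of sizes $D$ and $E$. For fixed $u$ and $v$, the block
$$
\bigl(K(uv\,de)\bigr)_{d,e}
$$
depends only on the \emph{product} $x=uv$, and the coefficients have disappeared. The variable $x$ runs over an interval of length about $MN/(DE)$. If this length exceeds $q^{1/2}$, completion shows that most blocks have small norm. The complete sums that appear are attached to the four corners of a rectangle in the block:
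\begin{equation}\label{eq-corr}
\Sigma(K;s,t,h)=\sum_{x\in\Fq}K(x)\ov{K(sx)}\,\ov{K(tx)}K(stx)\psi(hx).
\end{equation}
This explains the exponent. The shift by $+ab$ compares $(MN)^2$ points with a complete sum in three variables, of size $q^{3/2}$. Here we compare $MN$ points with a complete sum in one variable, of size $q^{1/2}$. Moreover, local monodromy is enough to control \eqref{eq-corr}, which is why no global hypothesis is needed.

The extraction of a small prime factor is a classical device for sums with \emph{multiplicative} coefficients, see Montgomery and Vaughan \cite{MV}, K\'atai \cite{Katai}, and Bourgain, Sarnak and Ziegler \cite{BSZ}. Its use for trace functions was suggested in \cite[Rem.~1.9]{FKM}. Korolev and Shparlinski \cite{KS} carried it out, and saved logarithmic factors for the M\"obius and divisor functions at length $q^{1/2+\delta}$. This is the closest earlier work, together with the trilinear estimate in \cite[\S1.2]{FKMS}, which saves a power when one sequence is a Dirichlet convolution with a short factor. All these arguments need the \emph{values} of the coefficients to factor. We avoid this by extracting a factor from both variables and passing to the norms of the blocks.

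\subsection*{Notation}

We write $[X]$ for the set of integers in $[1,X]$, and $\mc{D}\mc{U}=\{du\mid d\in\mc{D},\,u\in\mc{U}\}$. The letter $p$ denotes a prime. For finite sets $\mc{M},\mc{N}$ of positive integers, $\lambda(\mc{M},\mc{N})$ is the operator norm of the matrix $(K(mn))_{m\in\mc{M},n\in\mc{N}}$. Thus
$$
|B(K,\al,\be)|\leq\lambda(\mc{M},\mc{N})\|\al\|_2\|\be\|_2
$$
if $\al$ and $\be$ are supported on $\mc{M}$ and $\mc{N}$. The quantity $\lambda$ is symmetric, is non-decreasing in each set, and satisfies
\begin{equation}\label{eq-trivial}
\lambda(\mc{M},\mc{N})^2\leq\|K\|_{\infty}^2|\mc{M}||\mc{N}|.
\end{equation}

We fix a prime $\ell\neq q$ and identify $\ov{\mathbf{Q}}_{\ell}$ with $\Cc$. Kummer and Artin--Schreier sheaves are written $\mc{L}_{\chi}$ and $\mc{L}_{\psi(f)}$. For a sheaf $\mc{F}$, its dual is $\mc{F}^{\vee}$ and its pullback by $x\mapsto tx$ is $\mc{F}_t$.

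\section{Preliminaries}

\begin{definition}\label{def-trace}
An \emph{irreducible trace function} modulo $q$ is the trace function $K$ of a geometrically irreducible middle-extension sheaf $\mc{F}$ on $\mathbf{A}^1_{\Fq}$ which is pure of weight $0$ where it is lisse. Its \emph{conductor} is the sum of the rank, the number of singular points in $\mathbf{P}^1(\bFq)$, and all the Swan conductors. It is \emph{exceptional} if, on a dense open set, $\mc{F}$ is geometrically isomorphic to $\mc{L}_{\chi}\otimes\mc{L}_{\psi(bx)}$ for a character $\chi$ of $\Fqt$, possibly trivial, and some $b\in\Fq$.
\end{definition}

One has $|K|\leq\rank(\mc{F})$ by \cite{WeilII}. Exceptional sheaves have rank one. The next definition isolates what we use about $K$; the letter R stands for ``rectangle''.

\begin{definition}
Let $C\geq 1$. A function $K\colon\Fq\to\Cc$ has \emph{Property $\mathrm{R}(C)$} if $\|K\|_{\infty}\leq C$ and there is a set $\Lambda\subset\Fqt$, with $|\Lambda|\leq C$, such that the following holds. For each $s\in\Fqt-\Lambda$, all but at most $C$ elements $t\in\Fqt$ satisfy
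\begin{equation}\label{eq-R}
\max_{h\in\Fq}|\Sigma(K;s,t,h)|\leq Cq^{1/2}.
\end{equation}
\end{definition}

\begin{lemma}\label{lm-cover}
If $\mc{M}\subset\bigcup_i\mc{M}_i$ and $\mc{N}\subset\bigcup_j\mc{N}_j$, then
$$
\lambda(\mc{M},\mc{N})^2\leq\sum_{i,j}\lambda(\mc{M}_i,\mc{N}_j)^2.
$$
\end{lemma}

\begin{proof}
By monotonicity we may shrink the sets so that both covers are partitions. Let $\al_i$ and $\be_j$ be the restrictions of $\al$ and $\be$ to the parts. The bilinear form is at most $\sum_{i,j}\lambda(\mc{M}_i,\mc{N}_j)\|\al_i\|_2\|\be_j\|_2$, and we apply Cauchy's inequality to the sum over $(i,j)$.
\end{proof}

We also need three standard facts.

\begin{lemma}\label{lm-standard}
\emph{(1)} If $1\leq D\leq Y\leq X$ and $Y\geq 2$, the number of $u\in[X]$ with no prime factor in $(D,Y]$ is $\ll X\log(2D)/\log Y$.

\emph{(2)} For $U,V\geq 1$, the equation $u_1v_1=u_2v_2$ has $\ll UV\log(2U)$ solutions with $u_i\in[U]$ and $v_i\in[V]$.

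\emph{(3)} For $T\colon\Fq\to\Cc$ and $X\geq 1$, we have
$$
\sum_{x\in[X]}T(x)\ll\Bigl(\frac{X}{q}+\log q\Bigr)\max_{h\in\Fq}\Bigl|\sum_{x\in\Fq}T(x)\psi(hx)\Bigr|.
$$
\end{lemma}

\begin{proof}
Part (1) follows from the upper bound sieve \cite[Th.~2.2]{HR} and Mertens' formula. In (2), write $(u_1,u_2)=(ga,gb)$ with $a,b$ coprime. Then $(v_1,v_2)=(hb,ha)$ for an integer $h$, so there are at most $\sum_{a,b\leq U}UV/\max(a,b)^2$ solutions. Part (3) is the completion method \cite[\S12.2]{IK}, applied after removing the full periods.
\end{proof}

\section{An application to Kloosterman angles}

We deduce Corollary~\ref{cor-st} from Theorem~\ref{th-general}. Fix $j\geq 1$. Up to sign, the function
$$
K_j(x)=\frac{\sin((j+1)\theta_q(ax))}{\sin\theta_q(ax)}
$$
is, on $\Fqt$, the trace function of the $j$-th symmetric power of a dilate of the Kloosterman sheaf of rank $2$. That sheaf has geometric monodromy group $\mathrm{SL}_2$ (Proposition~\ref{pr-kl}). So the symmetric power is irreducible of rank $j+1\geq 2$, and it is not exceptional. Its conductor is $O(j)$. Applying \eqref{main-2} to the indicator functions of $\mc{A}$ and $\mc{B}$ gives
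$$
\frac{1}{|\mc{A}||\mc{B}|}\sum_{m\in\mc{A}}\sum_{n\in\mc{B}}K_j(mn)\ll_{j,\delta}\Bigl(\frac{MN}{|\mc{A}||\mc{B}|\log q}\Bigr)^{1/2}\longrightarrow 0.
$$
The corollary follows from Weyl's criterion for $\mathrm{SU}_2$.

\section{Reduction to complete exponential sums}

We now state the precise forms of our results. Throughout this section, $M$ and $N$ are integers with $1\leq M,N<q$, and $q\geq 3$.

\begin{theorem}\label{th-precise}
Let $K$ have Property $\mathrm{R}(C)$. Assume that $Z=\min(M,N,MNq^{-1/2})\geq 2$, and put
$$
\Delta=\frac{1}{\log Z}+\Bigl(\frac{\log\log q}{\log Z}\Bigr)^2.
$$
Then for all $\al$ and $\be$ we have
$$
B(K,\al,\be)\ll_C\|\al\|_2\|\be\|_2(MN\Delta)^{1/2},\qquad
B(K,\al,\be)\ll_C\|\al\|_{\infty}\|\be\|_{\infty}MN\Delta.
$$
\end{theorem}

This is non-trivial as soon as $Z$ exceeds every fixed power of $\log q$.

\begin{theorem}\label{th-two-sided}
Let $K$ have Property $\mathrm{R}(C)$, and let $1\leq D_0\leq D_1$ and $1\leq E_0\leq E_1$. Let $\mc{M}$ be the set of $m\in[M]$ with a divisor in $[D_0,D_1]$, and $\mc{N}$ the set of $n\in[N]$ with a divisor in $[E_0,E_1]$. Then
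$$
\lambda(\mc{M},\mc{N})^2\ll_C MN(\log q)^3\Bigl(\frac{1}{D_0}+\frac{1}{E_0^{1/2}}+\frac{1}{q^{1/4}}+\Bigl(\frac{D_1E_1q^{1/2}}{MN}\Bigr)^{1/2}\Bigr).
$$
\end{theorem}

\begin{remark}
Suppose that $M,N\asymp q^{1/2}$, and that both sequences are supported on integers larger than $q^{1/5}$ with no prime factor above $q^{\eps}$. We may take $D_0=q^{1/10}$, $E_0=q^{1/5}$, $D_1=q^{\eps}D_0$ and $E_1=q^{\eps}E_0$. The bilinear form then saves $q^{1/20-\eps}$. For comparison, with unrestricted supports the saving is $q^{1/64-\eps}$ in \cite{KMS1}, and $q^{1/32-\eps}$ for $k=2$ in \cite{BP}.
\end{remark}

\begin{theorem}\label{th-one-sided}
Let $K(x)=\Kl_k(ax;q)$ with $k\geq 2$ and $a\in\Fqt$. Assume that $MN<q$ and $M^2N\geq q^{1+\delta}$, where $\delta>0$. Let $E_0\geq(\log q)^4$, and let $\mc{N}$ be the set of $n\in[N]$ with a divisor in $[E_0,q^{\delta/2}]$. Then
$$
\lambda([M],\mc{N})^2\ll_{k,\delta}MNE_0^{-\delta/24}.
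$$
\end{theorem}

The two statements on complete sums that we need are the following. They are proved in Section~\ref{sec-end}.

\begin{theorem}\label{th-complete-1}
Every irreducible trace function which is not exceptional has Property $\mathrm{R}(C)$, for some $C$ depending only on its conductor.
\end{theorem}

\begin{theorem}\label{th-complete-2}
Let $K(x)=\Kl_k(ax;q)$ with $q>k\geq 2$ and $a\in\Fqt$. Let $e_1,\ldots,e_{2l}$ be positive integers less than $q/2$, one of which is different from all the others. Then
$$
\Bigl|\sum_{x\in\Fqt}\prod_{i=1}^{l}K(e_ix)\ov{K(e_{i+l}x)}\Bigr|\leq k^{2l}q^{1/2}.
$$
\end{theorem}

\subsection{Averaging the blocks}

\begin{proposition}\label{pr-block}
Let $K$ have Property $\mathrm{R}(C)$. Let $D,E\geq 1$ and $1\leq U,V\leq 2q$. Let $\mc{D},\mc{E}\subset[q-1]$ satisfy $|\mc{D}|\leq D$ and $|\mc{E}|\leq E$, and let $\mc{U}\subset[U]$ and $\mc{V}\subset[V]$. Then
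$$
\lambda(\mc{D}\mc{U},\mc{E}\mc{V})^2\ll_C|\mc{U}||\mc{V}||\mc{E}|+DEUV(\log q)\Bigl(\frac{1}{E^{1/2}}+\frac{1}{q^{1/4}}+\frac{q^{1/4}}{(UV)^{1/2}}\Bigr).
$$
\end{proposition}

\begin{proof}
For an integer $x$, let $A(x)$ be the matrix $(K(xde))_{d\in\mc{D},e\in\mc{E}}$. Lemma~\ref{lm-cover}, applied to the sets $u\mc{D}$ and $v\mc{E}$, gives
\begin{equation}\label{eq-blocks}
\lambda(\mc{D}\mc{U},\mc{E}\mc{V})^2\leq\sum_{u\in\mc{U}}\sum_{v\in\mc{V}}\|A(uv)\|^2.
\end{equation}
The number $\|A(x)\|^2$ is the norm of the Gram matrix with entries
$$
G_x(d_1,d_2)=\sum_{e\in\mc{E}}K(xd_1e)\ov{K(xd_2e)}.
$$
We split this matrix according to whether $d_2/d_1$, computed in $\Fqt$, lies in $\Lambda$ or not. The first part has at most $C$ non-zero entries in each row and each column, all bounded by $C^2|\mc{E}|$. Its norm is therefore at most $C^3|\mc{E}|$. We bound the second part by its Hilbert--Schmidt norm $H(x)$. Thus
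\begin{equation}\label{eq-gram}
\|A(x)\|^2\leq C^3|\mc{E}|+H(x),\qquad H(x)^2=\sum_{d_2/d_1\notin\Lambda}|G_x(d_1,d_2)|^2.
\end{equation}

Put $X=UV$. Opening the square, we get
$$
\sum_{x\in[X]}H(x)^2=\sum_{d_2/d_1\notin\Lambda}\ \sum_{e_1,e_2}\ \sum_{x\in[X]}K(xd_1e_1)\ov{K(xd_2e_1)}\,\ov{K(xd_1e_2)}K(xd_2e_2).
$$
After the change of variable $x\mapsto x/(d_1e_1)$, the complete sums attached to the inner sum are the sums $\Sigma(K;s,t,h)$ with $s=d_2/d_1$ and $t=e_2/e_1$. Given $d_1,d_2,e_1$, the bound \eqref{eq-R} fails for at most $C$ values of $e_2$. For these we bound the inner sum by $C^4X$. For the others we use Lemma~\ref{lm-standard}~(3). Hence
\begin{equation}\label{eq-second}
\sum_{x\in[X]}H(x)^2\ll D^2E^2\Bigl(\frac{X}{E}+\frac{X}{q^{1/2}}+q^{1/2}\log q\Bigr).
\end{equation}
By Cauchy's inequality and Lemma~\ref{lm-standard}~(2), we have
$$
\sum_{u\in\mc{U}}\sum_{v\in\mc{V}}H(uv)\ll(X\log q)^{1/2}\Bigl(\sum_{x\in[X]}H(x)^2\Bigr)^{1/2}.
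$$
Together with \eqref{eq-blocks}, \eqref{eq-gram} and \eqref{eq-second}, this proves the proposition.
\end{proof}

The first term of this bound has no logarithmic loss, and it involves the actual cardinalities of the sets. This matters when $\mc{D}$ consists of very small primes.

\subsection{Arbitrary coefficients}

We prove Theorem~\ref{th-precise}. If $q$ is bounded, or if $Z<(\log q)^{20}$, then $\Delta\gg 1$ and the result is trivial. So assume that $q$ is large and $Z\geq(\log q)^{20}$. Let $Y$ be the power of $2$ with $Z^{1/4}/2<Y\leq Z^{1/4}$. Then $\log Y\asymp\log Z$.

Below, $D$ and $E$ run over the powers of $2$ in $[1,Y]$. Put $\mc{P}_1=\{1\}$, and for $D\geq 2$ let $\mc{P}_D$ be the set of primes in $(D/2,D]$. Define
\begin{align*}
\mc{U}_D&=\{u\in[2M/D]\mid u\text{ has no prime factor in }(D,Y]\},&\mc{M}_D&=\mc{P}_D\,\mc{U}_D,\\
\mc{V}_E&=\{v\in[2N/E]\mid v\text{ has no prime factor in }(E,Y]\},&\mc{N}_E&=\mc{P}_E\mc{V}_E.
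\end{align*}
The sets $\mc{M}_D$ cover $[M]$. Indeed, if $m$ has no prime factor up to $Y$, then $m\in\mc{M}_1$. Otherwise let $p$ be its largest prime factor up to $Y$, and let $D$ be such that $p\in\mc{P}_D$; then $m/p\in\mc{U}_D$. In the same way, the sets $\mc{N}_E$ cover $[N]$.

Since $M,N\geq Y^4$, Lemma~\ref{lm-standard}~(1) applies. With Chebyshev's bound, it gives
\begin{equation}\label{eq-sizes}
|\mc{P}_D|\ll\frac{D}{\log 2D},\qquad|\mc{U}_D|\ll\frac{M\log 2D}{D\log Y},\qquad|\mc{M}_D|\ll\frac{M}{\log Y},
\end{equation}
and likewise for $\mc{V}_E$ and $\mc{N}_E$.

Put $\lambda_{D,E}=\lambda(\mc{M}_D,\mc{N}_E)$ and $L=(\log q)^{10}$. There are $\ll(\log\log q)^2$ pairs with $D,E<L$. For these we use \eqref{eq-trivial}, which gives
\begin{equation}\label{eq-small}
\lambda_{D,E}^2\ll\frac{MN}{(\log Y)^2}.
\end{equation}

Now suppose that $D\leq E$ and $E\geq L$. We apply Proposition~\ref{pr-block} to $\mc{P}_D,\mc{P}_E,\mc{U}_D,\mc{V}_E$, with $U=2M/D$ and $V=2N/E$. We have $DEUV=4MN$ and
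$$
\frac{q^{1/4}}{(UV)^{1/2}}\leq\Bigl(\frac{Y^2}{Z}\Bigr)^{1/2}\leq Z^{-1/4}\leq(\log q)^{-5}.
$$
Also $E^{-1/2}\leq(\log q)^{-5}$. Using \eqref{eq-sizes} for the first term, we find
\begin{equation}\label{eq-large}
\lambda_{D,E}^2\ll\frac{MN}{(\log Y)^2}\cdot\frac{\log 2D}{D}+\frac{MN}{(\log q)^4}.
\end{equation}
If $E\leq D$ and $D\geq L$, the same bound holds with $E$ in place of $D$, by symmetry.

Each of $D$ and $E$ takes $O(\log Y)$ values, and $\sum_D(\log(2D)/D)^{1/2}\ll 1$. Summing \eqref{eq-small} and \eqref{eq-large}, we therefore obtain
$$
\sum_{D,E}\lambda_{D,E}^2\ll MN\Delta,\qquad\sum_{D,E}\lambda_{D,E}\ll(MN)^{1/2}\Delta\log Y.
$$
The first estimate and Lemma~\ref{lm-cover} give the first bound of the theorem. For the second bound, assign each $m$ to one set $\mc{M}_D$ containing it, and each $n$ to one set $\mc{N}_E$. Then
$$
|B(K,\al,\be)|\leq\|\al\|_{\infty}\|\be\|_{\infty}\sum_{D,E}\lambda_{D,E}|\mc{M}_D|^{1/2}|\mc{N}_E|^{1/2}\ll\|\al\|_{\infty}\|\be\|_{\infty}MN\Delta.
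$$
This proves Theorem~\ref{th-precise}.\qed

\subsection{Restricted supports}

\begin{proof}[Proof of Theorem~\ref{th-two-sided}]
We may assume that $D_1\leq M$ and $E_1\leq N$. For $D=2^iD_0\leq D_1$ with $i\geq 0$, let $\mc{D}$ be the set of integers in $[D,2D)\cap[1,D_1]$. The sets $\mc{D}[M/D]$ cover $\mc{M}$. We cover $\mc{N}$ in the same way by sets $\mc{E}[N/E]$. Proposition~\ref{pr-block}, with $2D$ and $2E$ as bounds for the cardinalities, gives
$$
\lambda(\mc{D}[M/D],\mc{E}[N/E])^2\ll\frac{MN}{D}+MN(\log q)\Bigl(\frac{1}{E^{1/2}}+\frac{1}{q^{1/4}}+\Bigl(\frac{DEq^{1/2}}{MN}\Bigr)^{1/2}\Bigr).
$$
There are $O((\log q)^2)$ pairs $(D,E)$, and we conclude by Lemma~\ref{lm-cover}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-one-sided}]
The hypotheses force $\delta<1$. We may assume that $E_0\leq q^{\delta/2}$, since otherwise $\mc{N}$ is empty, and then that $q$ is large in terms of $k$ and $\delta$. Let $E=2^jE_0\leq\min(N,q^{\delta/2})$ with $j\geq 0$. Let $\mc{E}$ be the set of integers in $[E,2E)$, and put $V=N/E$. The sets $\mc{E}[V]$ cover $\mc{N}$. Define
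$$
T(x,y)=\sum_{e\in\mc{E}}K(xe)\ov{K(ye)},\qquad l=\Bigl\lceil\frac{2\log q}{\log E}\Bigr\rceil.
$$
We have $l\leq 3\log q/\log E\leq\log q$. Hence $l^2\leq E^{1/2}$ and $(l^2/E)^l\leq 1/q$.

At most $l^{2l}(2E)^l$ tuples in $\mc{E}^{2l}$ have no entry occurring exactly once, since such a tuple takes at most $l$ values. We treat these trivially and apply Theorem~\ref{th-complete-2} to the others. This gives
\begin{align*}
\sum_{x,y\in\Fqt}|T(x,y)|^{2l}&=\sum_{e_1,\ldots,e_{2l}\in\mc{E}}\Bigl|\sum_{x\in\Fqt}\prod_{i=1}^{l}K(e_ix)\ov{K(e_{i+l}x)}\Bigr|^2\\
&\leq k^{4l}\bigl(l^{2l}(2E)^lq^2+(2E)^{2l}q\bigr)\leq 2q(2k^2E)^{2l}.
\end{align*}

Since $MV<q$, the divisor bound shows that the map $(m_1,m_2,v)\mapsto(m_1v,m_2v)$ from $[M]^2\times[V]$ to $(\Fqt)^2$ has fibers of size at most $q^{\delta/4}/2$. The Gram matrix of the block $[M]\times v\mc{E}$ has entries $T(m_1v,m_2v)$, and we bound it by its Hilbert--Schmidt norm. By Lemma~\ref{lm-cover} and the inequalities of Cauchy and H\"older,
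\begin{align*}
\lambda([M],\mc{E}[V])^2&\leq V^{1/2}\Bigl(\sum_{m_1,m_2,v}|T(m_1v,m_2v)|^2\Bigr)^{1/2}\\
&\leq V^{1/2}(M^2V)^{\frac12-\frac{1}{2l}}\bigl(q^{1+\delta/4}(2k^2E)^{2l}\bigr)^{\frac{1}{2l}}
=2k^2MN\Bigl(\frac{q^{1+\delta/4}E}{M^2N}\Bigr)^{\frac{1}{2l}}.
\end{align*}
The last factor is at most $q^{-\delta/(8l)}\leq E^{-\delta/24}$. We sum over $E$ using Lemma~\ref{lm-cover}.
\end{proof}

\section{Algebraic preliminaries}

We use Deligne's Riemann Hypothesis \cite{WeilII} in the following form, which combines it with the trace formula and the Euler--Poincar\'e formula (see \cite[Ch.~2]{GKM}).

\begin{proposition}\label{pr-rh}
Let $\mc{G}$ be lisse and pure of weight $0$ on a dense open subset $W$ of $\Gm$ over $\Fq$, whose complement in $\Gm$ has $w$ geometric points. If $H^2_c(W_{\bFq},\mc{G})=0$, then the trace function $t_{\mc{G}}$ satisfies
$$
\Bigl|\sum_{x\in W(\Fq)}t_{\mc{G}}(x)\Bigr|\leq\Bigl(w\rank(\mc{G})+\sum_{x\in\mathbf{P}^1(\bFq)}\Swan_x(\mc{G})\Bigr)q^{1/2}.
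$$
\end{proposition}

Recall that $H^2_c(W_{\bFq},\mc{G})$ is, up to a Tate twist, dual to the space of geometric invariants of $\mc{G}^{\vee}$. Recall also that the breaks of a tensor product at a point are at most the largest break of the factors.

\begin{proposition}\label{pr-kl}
Let $q>k\geq 2$.

\emph{(1)} For every tuple $\ch$, the function $(-1)^{k-1}\Kl_k(x;\ch,q)$ is the trace function of a lisse sheaf of rank $k$ on $\Gm$. This sheaf is geometrically irreducible and pure of weight $0$. It is tame at $0$, and all its breaks at $\infty$ are equal to $1/k$.

\emph{(2)} When all characters are trivial, this sheaf $\KL$ has geometric monodromy group $\mathrm{SL}_k$ or $\mathrm{Sp}_k$. If $t_1,\ldots,t_{2l}\in\Fqt$ and there is an index $i$ such that $t_j\neq\pm t_i$ for all $j\neq i$, then
$$
H^2_c\Bigl(\mathbf{G}_{m,\bFq},\bigotimes_{j=1}^{l}\KL_{t_j}\otimes\KL_{t_{j+l}}^{\vee}\Bigr)=0.
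$$
\end{proposition}

Part (1) is due to Deligne and Katz, see \cite[Th.~4.1.1]{GKM} and \cite[Prop.~6.1]{KMS2}. The monodromy group is computed in \cite[Th.~11.1]{GKM}. The vanishing statement is a special case of \cite[Th.~1.5]{SP}, whose application to $\KL$ is explained in Section~3 of that paper.

Finally we need the structure of wild inertia in large characteristic. It is well known, and we include the short argument.

\begin{lemma}\label{lm-wild}
Let $\rho$ be an $\ell$-adic representation of dimension $r$ of the absolute Galois group $I$ of $\bFq((1/x))$, with Swan conductor at most $c$, where $c\geq 1$. Put $\nu=r!$, assume that $q>\nu c$, and let $y^{\nu}=x$. Then the restriction of $\rho$ to the wild inertia group $P$ is a direct sum of characters $\mc{L}_{\psi(f(y))}$, with $f\in y\bFq[y]$ of degree at most $\nu c$.

Distinct polynomials in $y\bFq[y]$ of degree less than $q$ define distinct characters of $P$.
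\end{lemma}

\begin{proof}
The group $P$ acts through a finite $q$-group. The degrees of its irreducible representations are powers of $q$, and $r<q$, so $\rho|P$ is a sum of characters. The procyclic group $I/P$ permutes these characters. Each of them is therefore fixed by the subgroup $I'$ of index $\nu$ which corresponds to $\bFq((1/y))$.

The group $I'$ is a semidirect product of $P$ and $I'/P$. So each such character extends to a character $\theta$ of $I'$ of $q$-power order. The Swan conductor of $\theta$ is a break of $\rho|I'$, hence is at most $\nu c<q$. By Artin--Schreier--Witt theory, a character of order divisible by $q^2$ has Swan conductor at least $q$. Thus $\theta^q=1$, and $\theta=\mc{L}_{\psi(f(y))}$ for a polynomial $f\in y\bFq[y]$ whose degree, if $f\neq 0$, is the Swan conductor of $\theta$.

For the last assertion, a non-zero difference of two such polynomials has degree prime to $q$. This degree is the Swan conductor of the corresponding character, which is therefore non-trivial on $P$.
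\end{proof}

\section{Conclusion of the proof}\label{sec-end}

\begin{proof}[Proof of Theorem~\ref{th-complete-1}]
Let $\mc{F}$ be the sheaf, $r$ its rank and $c$ its conductor, and put $\nu=r!$. We may assume that $q>\nu c$, since otherwise we can take $\Lambda=\Fqt$.

Given $s,t\in\Fqt$, we work on the open subset of $\Gm$ where $\mc{F}$, $\mc{F}_s$, $\mc{F}_t$ and $\mc{F}_{st}$ are all lisse. There, the summand of $\Sigma(K;s,t,h)$ is the trace function of
$$
\mc{F}\otimes\mc{L}_{\psi(hx)}\otimes\mc{H}^{\vee},\qquad\text{where }\mc{H}=\mc{F}_s\otimes\mc{F}_t\otimes\mc{F}_{st}^{\vee}.
$$
The rank and the Swan conductors of this sheaf, and the number of omitted points, are bounded in terms of $c$. By Proposition~\ref{pr-rh}, the sum is $O_c(q^{1/2})$ unless the geometric space $\Hom(\mc{F}\otimes\mc{L}_{\psi(hx)},\mc{H})$ is non-zero. As $\mc{F}$ is irreducible, this would give a geometric embedding
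\begin{equation}\label{eq-embed}
\mc{F}\otimes\mc{L}_{\psi(hx)}\hookrightarrow\mc{H}.
\end{equation}
Call $(s,t)$ \emph{degenerate} if \eqref{eq-embed} exists for some $h$. We must show that, apart from $O_c(1)$ values of $s$, each $s$ belongs to only $O_c(1)$ degenerate pairs $(s,t)$.

\smallskip
\textbf{Case 1} (a singular point in $\Gm$). Let $S$ be the set of singular points of $\mc{F}$ in $\bFq^{\times}$, and let $x_0\in S$. The inertia group at $x_0$ acts non-trivially on the left side of \eqref{eq-embed}, hence on some factor of $\mc{H}$. So for a degenerate pair, one of $s$, $t$ and $st$ lies in $x_0^{-1}S$. If $s\notin x_0^{-1}S$, this leaves at most $2c$ values of $t$.

\smallskip
\textbf{Case 2} ($\mc{F}$ is lisse on $\Gm$). Let $\mc{C}_{\infty}$ be the set of polynomials attached by Lemma~\ref{lm-wild} to $\mc{F}$ at $\infty$. Let $\mc{C}_0$ be the analogous set at $0$, for the coordinate $1/x$. Each has at most $r$ elements.

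For each $s$ and each $t$, fix roots $\sigma$ and $\tau$ with $\sigma^{\nu}=s$ and $\tau^{\nu}=t$. The dilation $x\mapsto sx$ lifts to $y\mapsto\sigma y$, so the polynomials of $\mc{F}_s$ at $\infty$ are the $f(\sigma y)$ with $f\in\mc{C}_{\infty}$. Suppose that \eqref{eq-embed} holds, and restrict it to wild inertia at $\infty$. By Lemma~\ref{lm-wild}, for \emph{every} $f\in\mc{C}_{\infty}$ there are $f_1,f_2,f_3\in\mc{C}_{\infty}$ such that
\begin{equation}\label{eq-poly}
f(y)+hy^{\nu}=f_1(\sigma y)+f_2(\tau y)-f_3(\sigma\tau y).
\end{equation}
At $0$ the same holds for $\mc{C}_0$, without the term $hy^{\nu}$ and with $\sigma^{-1},\tau^{-1}$ in place of $\sigma,\tau$.

We claim that there are $b\in\bFq^{\times}$, an integer $j$ with $1\leq|j|\leq\nu c$, and a set $\mc{T}\subset\bFq$ with $|\mc{T}|\leq r^2$, all depending only on $\mc{F}$, such that every degenerate pair satisfies
\begin{equation}\label{eq-key}
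b=b_1\sigma^j+b_2\tau^j-b_3\sigma^j\tau^j\qquad\text{for some }b_1,b_2,b_3\in\mc{T}.
\end{equation}
There are three situations in which we can see this.
\begin{itemize}
\item Some $f\in\mc{C}_0$ has a non-zero term $by^i$. We compare coefficients of $y^i$ in the relation at $0$, and take $j=-i$.
\item Some $f\in\mc{C}_{\infty}$ has a non-zero term $by^j$ with $j\neq\nu$. We compare coefficients of $y^j$ in \eqref{eq-poly}.
\item The set $\mc{C}_{\infty}$ contains two polynomials with different coefficients of $y^{\nu}$. We subtract the two relations \eqref{eq-poly}, which removes $h$, and compare coefficients of $y^{\nu}$. Here $j=\nu$, and $\mc{T}$ consists of the differences of such coefficients.
\end{itemize}

If none of these occurs, then $\mc{F}$ is tame at $0$ and $\mc{C}_{\infty}=\{b'y^{\nu}\}$ for some $b'\in\bFq$. The sheaf $\mc{F}\otimes\mc{L}_{\psi(-b'x)}$ is then irreducible, lisse on $\Gm$, and tame at $0$ and $\infty$. The tame fundamental group of $\Gm$ over $\bFq$ is abelian, so this is a tame sheaf $\mc{L}$ of rank one. Since $\mc{F}$ is defined over $\Fq$, its geometric isomorphism class is fixed by Frobenius. Hence $b'\in\Fq$, and $\mc{L}$ has order dividing $q-1$. This means that $\mc{F}$ is exceptional, which was excluded. The claim is proved.

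Let $\Lambda$ be the set of $s$ such that $b=b_1\sigma^j$ for some $b_1\in\mc{T}$. As $b\neq 0$, we have $|\Lambda|\leq r^2|j|$. For $s\notin\Lambda$, equation \eqref{eq-key} reads
$$
(b_2-b_3\sigma^j)\tau^j=b-b_1\sigma^j\neq 0.
$$
So each triple $(b_1,b_2,b_3)$ determines $\tau^j$, and there are at most $r^6|j|$ values of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-complete-2}]
Since $0<e_j<q/2$, the elements $t_j=ae_j$ satisfy the condition of Proposition~\ref{pr-kl}~(2). The tensor product there is lisse of rank $k^{2l}$ on $\Gm$ and tame at $0$, and its breaks at $\infty$ are at most $1/k$. We apply Proposition~\ref{pr-rh} with $w=0$.
\end{proof}

We can now deduce the theorems of the introduction. In each of them we may assume that $q$ is large.

\begin{proof}[Proof of Theorems~\ref{th-main}, \ref{th-general} and~\ref{th-power}]
In the range \eqref{new-range} we have $Z\geq q^{\delta}$, so $\Delta\ll_{\delta}1/\log q$. Theorem~\ref{th-general} thus follows from Theorems~\ref{th-precise} and~\ref{th-complete-1}.

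By Proposition~\ref{pr-kl}~(1), the function $\Kl_k(ax;\ch,q)$ agrees on $\Fqt$, up to sign, with an irreducible trace function of conductor at most $k+3$. It is not exceptional, because the rank is $k\geq 2$. This gives Theorem~\ref{th-main}.

For Theorem~\ref{th-power}, we take $D_0=E_0=q^{\gamma}$ and $D_1=E_1=q^{\delta/4}$ in Theorem~\ref{th-two-sided}. As $\gamma\leq\delta/4<1/4$, we get $\lambda(\mc{M},\mc{N})^2\ll MNq^{-\gamma/2}(\log q)^3$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-third}]
Part (1) is Theorem~\ref{th-one-sided} with $E_0=q^{\gamma}$.

For (2), the hypotheses imply that $M,N>q^{\delta}$ and $\delta<1$. Take $E_0=(\log q)^{48/\delta}$. Let $\mc{M}\subset[M]$ and $\mc{N}\subset[N]$ consist of the integers with a divisor in $[E_0,q^{\delta/2}]$, and let $\mc{M}'$ and $\mc{N}'$ be their complements. By Theorem~\ref{th-one-sided} and symmetry, both $\lambda([M],\mc{N})^2$ and $\lambda(\mc{M},[N])^2$ are $\ll MN(\log q)^{-2}$. By \eqref{eq-trivial} and Lemma~\ref{lm-standard}~(1), we have
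$$
\lambda(\mc{M}',\mc{N}')^2\ll MN\Bigl(\frac{\log\log q}{\log q}\Bigr)^2.
$$
We conclude by Lemma~\ref{lm-cover}.
\end{proof}

\section{The limit of the method}\label{sec-limit}

We show that Theorem~\ref{th-precise} gives the right order of magnitude for functions with Property R, for instance when $M=2N$ and $q^{1/4+\delta}\leq N\leq q^{1/3-\delta}$. The function constructed below is a random perturbation, so it does not contradict the power saving that one expects for trace functions.

\begin{proposition}
Let $\delta>0$ and $C\geq 1$, and let $q$ be large in terms of $\delta$ and $C$. Assume that $2\leq 2N\leq M$ and $M^2N\leq q^{1-\delta}$. If $K$ has Property $\mathrm{R}(C)$, then there are a function $K'$ with Property $\mathrm{R}(C+3)$ and coefficients $\al,\be$ with values in $\{0,\pm1\}$ such that
$$
|B(K',\al,\be)|\geq\|\al\|_2^2\|\be\|_2^2\gg\frac{MN}{\log M}.
$$
\end{proposition}

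\begin{proof}
Let $\alpha_p$, for primes $p\in(M/2,M]$, and $\beta_n$, for $n\in[N]$, be independent uniform random signs. Put $\alpha_m=0$ for all other $m$. The products $pn$ are distinct and less than $q$, and they form a set $S\subset\Fqt$ with $|S|=\|\al\|_2^2\|\be\|_2^2\gg MN/\log M$. Define $\xi(pn)=\alpha_p\beta_n$, and $\xi=0$ outside $S$. Then $B(\xi,\al,\be)=|S|$, so one of the two functions $K'=K\pm\xi$ satisfies the required lower bound. It remains to choose the signs so that both have Property $\mathrm{R}(C+3)$.

Suppose that $(t_1,t_2,t_3,t_4)=(1,s,t,st)$ has distinct entries. This excludes $s=1$ and, for each other $s$, at most three values of $t$. The difference $\Sigma(K\pm\xi;s,t,h)-\Sigma(K;s,t,h)$ is a signed sum of $15$ terms
$$
W=\sum_{x\in\Fq}w(x)\prod_{i\in J}\xi(t_ix),\qquad\emptyset\neq J\subset\{1,2,3,4\},
$$
where $w$ is not random and $|w|\leq C^3$.

Only those $x$ contribute for which $t_ix=p_in_i\in S$ for all $i\in J$, and there are at most $MN$ of them. For such an $x$, let $Q(x)$ be the set of integers occurring an odd number of times among the $n_i$. By orthogonality,
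$$
\Ee|W|^2\leq C^6\,|\{(x,x')\mid Q(x)=Q(x')\}|.
$$
If $Q(x)$ contains an element $n$, then $t_ix'=pn$ for some $i$ and $p$. So there are at most $4M$ choices of $x'$ for each such $x$. If $Q(x)$ is empty, then $n_i=n_j$ for some $i\neq j$. Hence $p_it_j=p_jt_i$ in $\Fq$, and $p_i\neq p_j$. As $M^2<q$, this determines $p_i$ and $p_j$, so there are at most $6N$ such $x$. Altogether,
$$
\Ee|W|^2\leq C^6(4M^2N+36N^2)\ll_C q^{1-\delta}.
$$

Now $W$ is a polynomial of degree at most $8$ in independent signs. By Bonami's inequality \cite[Th.~9.21]{OD}, we have $\Ee|W|^{2l}\ll_l(\Ee|W|^2)^l$ for every $l\geq 1$. Taking $l>4/\delta$, we see that $|W|>q^{1/2}/15$ with probability $O_{C,\delta}(q^{-4})$. There are at most $15q^3$ choices of $(s,t,h,J)$. So for some choice of signs all the differences are at most $q^{1/2}$, and then both functions $K\pm\xi$ have Property $\mathrm{R}(C+3)$.
\end{proof}

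\end{document}
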